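\documentclass[runningheads]{llncs}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}

\def\NLUFP{Non-Linear UFP-Cover}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\supply}{\mathrm{supply}}
\newcommand{\need}{\mathrm{need}}
\newcommand{\loss}{\mathrm{loss}}

\title{A Polynomial-Time Approximation Scheme for Non-Linear Unsplittable Flow-Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{A PTAS for Non-Linear Unsplittable Flow-Cover}
\institute{}

\begin{document}
\maketitle

\section{Introduction}

\begin{abstract}
In the Unsplittable Flow-Cover problem on a line, a demand at every point has to be met by items, each of which is available on an interval. In its non-linear version we also choose the height of each item, and the cost is an arbitrary non-decreasing function of that height. Fielbaum, Morales and Verschae gave a $(4+\varepsilon)$-approximation for this version. For the classical one, the best ratio known in polynomial time has been~$4$ since the work of Bar-Noy et al.\ in 2000.

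We give a deterministic polynomial-time $(1+\varepsilon)$-approximation for the non-linear problem, for every fixed $\varepsilon>0$. The cost functions may be given by oracles, the numbers may be exponentially large, and all demands are met in full. In particular, the classical problem admits a PTAS. Known hardness results rule out a fully polynomial or an efficient scheme under standard assumptions.

The algorithm is a dynamic program over intervals. Its analysis uses two systems of prices, obtained from Brouwer's fixed point theorem, to show that a near-optimal solution can be built while remembering only logarithmically many bits about the items that enter each interval.
\end{abstract}

Capacitated covering problems are usually attacked through the knapsack-cover inequalities of Carr et al.~\cite{CFLP}. These often give a constant approximation ratio, but their integrality gap is already $2$ for a single constraint, so an approximation scheme calls for other tools. We develop such tools for constraints that are arranged along a line.

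An instance of the Unsplittable Flow-Cover problem on a line (UFP-cover) consists of points $I=\{1,\ldots,k\}$ with demands $D_t\in\mathbb{N}$, and a set $N$ of $n$ items. Item $i$ has an interval $I_i\subseteq I$, a height and a cost. We look for a cheapest set of items whose heights add up to at least $D_t$ at every point $t$. Fielbaum, Morales and Verschae~\cite{FMV} introduced the more general \emph{\NLUFP{}} problem. There, item $i$ comes with a non-decreasing function $f_i:\mathbb{N}\to\mathbb{Q}_{\ge0}\cup\{\infty\}$, and the task is to solve
\[
\OPT=\min\Bigl\{\sum_{i\in N}f_i(x_i)\;:\; x\in\mathbb{N}^N,\ \sum_{i:\,t\in I_i}x_i\ge D_t\ \text{ for all } t\in I\Bigr\}.
\]
In the \emph{list model} the values of each $f_i$ are written out up to the largest demand. In the \emph{oracle model} the demands are encoded in binary, and an oracle returns $f_i(x)$ using polynomially many bits. The oracle model contains the list model and also UFP-cover with arbitrary numbers. The main result of~\cite{FMV} for this problem is a ratio of $4$ in the list model and of $4+\varepsilon$ in the oracle model.

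We prove that \NLUFP{} has a polynomial-time approximation scheme (PTAS) in the oracle model (Theorem~\ref{thm:main}). To our knowledge, no ratio below $4$ was known in polynomial time, even for classical UFP-cover.

\medskip
\noindent\emph{Motivation.}
Non-linear costs describe, for example, power plants with start-up costs and bus lines with economies of scale~\cite{FMV}. The classical problem also underlies two well-studied questions. Offline general caching, where pages have arbitrary sizes and costs, is a special case of it~\cite{BBFNS}, and therefore has a PTAS as well. The single-machine scheduling problem $1||\sum f_j$ reduces to UFP-cover at the loss of a factor~$e$~\cite{HMW}. Combined with our theorem, that reduction gives a ratio of $e+\varepsilon$ in polynomial time, where the previous ratio was $4+\varepsilon$~\cite{CMSV}.

\medskip
\noindent\emph{Related Work.}
The $4$-approximation for UFP-cover is due to Bar-Noy et al.~\cite{BBFNS}. Better ratios were known with more time or under additional assumptions. H\"ohn, Mestre and Wiese~\cite{HMW} gave a quasi-polynomial time approximation scheme for quasi-polynomially bounded heights. Cristi and Wiese~\cite{CW} studied special cost structures when the demands may be slightly violated, and Cristi, Mari and Wiese~\cite{CMW} gave a parameterized approximation scheme for unit costs. The recent progress on general scheduling objectives by Armbruster, Rohwedder and Wiese~\cite{ARW} also takes quasi-polynomial time.

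On the negative side, general caching is strongly NP-hard~\cite{CWMX}, even for unit costs and sizes in $\{1,2,3\}$~\cite{FS}. This excludes a fully polynomial scheme unless $\mathrm{P}=\mathrm{NP}$, already in the list model. Moreover, UFP-cover with unit costs is W[1]-hard when parameterized by the size of the solution~\cite{CMW}. Hence the degree of the running time in our theorem has to grow as $\varepsilon\to0$, unless $\mathrm{FPT}=\mathrm{W}[1]$.

For the packing version of the problem, Grandoni, M\"omke and Wiese~\cite{GMW} found a PTAS. Their result does not transfer to covering, since taking complements does not preserve approximation ratios. We do borrow from that line of work~\cite{AGLW,GMW} the idea of creating slack, accounting exactly for the items that are large relative to it, and treating the others approximately along a recursive partition. We also use random shifting as in Arora~\cite{Arora}, rounding by size classes as in Kolliopoulos and Stein~\cite{KS}, and a bound of Chakrabarty, Grant and K\"onemann~\cite{CGK} for priority line cover.

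\medskip
\noindent\emph{Our Contribution.}
We break each item into \emph{segments} of geometrically increasing cost, and run a dynamic program that recursively splits $I$ into a constant number of subintervals. The segments that contain the current subinterval matter only through their total size. The difficulty lies with segments that were paid for earlier and end inside it. There are too many such sets to enumerate, paying again at every step is too expensive, and forgetting them loses coverage. We show that it is enough to remember sets from one family of polynomial size, which is computed in advance.

The natural remedy for lost coverage is to add a few cheap segments to the optimal solution. Such segments need not exist, because the optimum may already use everything that is cheap near some point. In that case, however, the optimum is easy to describe there. H\"ohn et al.~\cite{HMW} exploit this alternative within each group of similar items. We apply it to all items at once by putting \emph{prices} on the points. Segments of the solution that are hard to remember create a need for extra coverage, and an unused segment is supplied once the prices on its interval exceed its cost. At prices that balance the two, the extra segments are cheap, and most of the remaining information is captured by a threshold rule.

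We use this argument twice. The first system of prices creates a surplus at every point, and gives a short description of the segments that are larger than the surplus (Section~\ref{sec:large}). The second one handles the smaller segments (Section~\ref{sec:small}) and also determines where the line is split (Section~\ref{sec:plan}). The prices appear only in the analysis, and the algorithm never computes them.

\section{A Dynamic Program for \NLUFP{}}\label{sec:dp}

We begin with instances in which each item is a short list of segments with small integer costs. Section~\ref{sec:oracle} reduces arbitrary cost functions to this form.

\subsection{Segments and Plans}

A \emph{segmented instance} has points, demands and items as before, together with a set $\Seg$ of segments. Each segment $j$ belongs to one item and inherits its interval, which we write as $I_j=[l_j,r_j]$. It has an integer size $p_j\ge1$, an integer cost $c_j\in\{1,\ldots,C\}$, and \emph{density} $d_j=c_j/p_j$. For a vector $v$ and a set $X$ of indices we write $v(X)=\sum_{j\in X}v_j$. In a set $X\subseteq\Seg$ we pay only for the most expensive segment of each item, that is, we pay
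\[
f(X)=\sum_{i\in N}\max\{c_j: j\in X \text{ belongs to } i\},\qquad\text{where }\max\emptyset=0 .
\]
The function $f$ is monotone and subadditive, and $f(X)\le c(X)$. We call $X$ a \emph{cover} if $\sum_{j\in X:\,t\in I_j}p_j\ge D_t$ for all $t\in I$.

We assume that $\Seg$ is a non-empty cover. By adding a point with demand zero, we also assume that $I_j\ne I$ for all $j$. A segment $j$ \emph{cuts} an interval $J$ if $I_j\cap J\neq\emptyset$ and $J\not\subseteq I_j$. In any partition of $I$ into intervals, $j$ cuts at most two parts.

Fix a constant $\delta\in(0,1)$. For segmented instances, \emph{polynomial} means polynomial in $C$ and in the encoding length of the instance, with an exponent that may depend on $\delta$.

\begin{definition}
Let $b$ and $H$ be positive integers, and let $\FF$ be a family of subsets of $\Seg$ with $\emptyset\in\FF$. A \emph{plan} is a rooted tree with all leaves at depth $H$. Each node $u$ has an interval $J_u$ and a \emph{carried} set $X_u\in\FF$, and each inner node has a \emph{purchased} set $P_u\subseteq\Seg$. We require that
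\begin{itemize}
\item the root has $J_u=I$ and $X_u=\emptyset$;
\item each inner node $u$ has between $1$ and $b$ children, whose intervals partition $J_u$;
\item $X_v\subseteq X_u\cup P_u$ for every child $v$ of $u$.
\end{itemize}
The edge from $u$ to a child $v$ \emph{credits} segment $j$ if $j\in X_u\cup P_u$, $J_v\subseteq I_j$ and $J_u\not\subseteq I_j$. The \emph{path of} a point $t$ consists of the nodes whose intervals contain $t$. The plan is \emph{feasible} if, for every $t$, the sizes credited along the path of $t$ sum to at least $D_t$. Its \emph{cost} is $\sum_u f(P_u)$.
\end{definition}

A plan may pay for a segment several times, but it never counts it twice at the same point.

\begin{lemma}\label{lm:sound}
For a feasible plan, $X=\bigcup_uP_u$ is a cover and $f(X)$ is at most the cost of the plan.
\end{lemma}
\begin{proof}
By induction on the depth, every carried set is contained in $X$. A segment credited on the path of $t$ therefore lies in $X$, and its interval contains $t$. The intervals along the path are nested, so at most one edge of the path credits it. Thus $X$ is a cover. The cost bound is the subadditivity of $f$.\qed
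\end{proof}

\subsection{Computing the Cheapest Plan}

\noindent\textbf{Algorithm description.}
Consider a subtree of a plan whose top node has depth $\ell$, interval $J$ and carried set $X$. Its \emph{deficit} is the maximum, over $t\in J$, of $D_t$ minus the size credited on the path of $t$ inside the subtree. Let $R(\ell,J,X,B)$ be the least deficit of such a subtree of cost at most $B$. Then $R(H,J,X,B)=\max_{t\in J}D_t$. The subtrees of different children interact only through the budget, so for $\ell<H$ we have
\begin{equation}\label{eq:dp}
R(\ell,J,X,B)=\min\ \max_{r}\Bigl(R(\ell+1,J_r,X_r,B_r)-p\bigl(\{j\in X\cup P: J_r\subseteq I_j,\ J\not\subseteq I_j\}\bigr)\Bigr).
\end{equation}
The minimum ranges over partitions of $J$ into at most $b$ intervals $J_r$, sets $X_r\in\FF$, integers $B_r\ge0$ and sets $P\subseteq\Seg$, subject to $\bigcup_rX_r\subseteq X\cup P$ and $f(P)+\sum_rB_r\le B$. The table is indexed by costs and only stores sizes, so large sizes cause no difficulty. Algorithm~\ref{alg:dp} summarizes the procedure.

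\begin{algorithm}
\caption{Dynamic Program for Segmented Instances.}\label{alg:dp}
\begin{algorithmic}[1]
\State Compute $b$, $H$ and $\FF$ as in Lemma~\ref{lm:structure}.
\For{$\ell=H,H-1,\ldots,0$}
\State Compute $R(\ell,J,X,B)$ for all intervals $J$, all $X\in\FF$ and all $B\in\{0,\ldots,2c(\Seg)\}$.
\EndFor
\State Find the least $B$ with $R(0,I,\emptyset,B)\le0$, and a plan attaining this entry.
\State \textbf{return} the union of the purchased sets of that plan.
\end{algorithmic}
\end{algorithm}

\noindent\textbf{Analysis.}
The heart of the analysis is the existence of a cheap plan whose carried sets come from a small family.

\begin{lemma}\label{lm:structure}
There is a number $b$ that depends only on $\delta$, and one can compute in polynomial time a polynomially bounded $H$ and a family $\FF$, such that the following holds. For every cover $O$ there is a feasible plan of cost at most $f(O)+\delta\,c(O)$.
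\end{lemma}

We postpone its proof and first derive the guarantee of the algorithm.

\begin{theorem}\label{thm:segmented}
Algorithm~\ref{alg:dp} runs in polynomial time and returns a cover $X$ with $f(X)\le f(O)+\delta\,c(O)$ for every cover $O$.
\end{theorem}
\begin{proof}
Since $f(O)+\delta c(O)\le2c(\Seg)$, the bound follows from Lemmas~\ref{lm:sound} and~\ref{lm:structure}. The table has polynomial size. As $b$ is constant, there are polynomially many choices for the $J_r$, $X_r$ and $B_r$ in~\eqref{eq:dp}. It remains to find the best $P$ for each choice.

The \emph{type} of an item $i$ is the set of indices $r$ with $J_r\subseteq I_i$ and $J\not\subseteq I_i$. It is a possibly empty range of consecutive indices, so there are at most $b^2+1$ types. We enumerate how the budget for $P$ is divided among the types. Within one type, it is best to maximize the total size of its segments in $X\cup P$, subject to the budget and to purchasing its segments in $\bigcup_rX_r\setminus X$. For each item this amounts to choosing a number $a\in\{0,\ldots,C\}$, at least as large as the cost of each mandatory segment, and purchasing all its segments of cost at most $a$. This is a multiple-choice knapsack problem with polynomially bounded integer costs, which the usual dynamic program solves exactly.\qed
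\end{proof}

The next three sections prove Lemma~\ref{lm:structure}. Throughout them we use
\[
M=\lceil 4000/\delta\rceil\qquad\text{and}\qquad \sigma(x)=\min\{1,\max\{0,x\}\}.
\]

\section{Prices for Large Segments}\label{sec:large}

Both systems of prices come from the following standard consequence of Brouwer's theorem; see~\cite{HS} for the general principle.

\begin{lemma}\label{lm:brouwer}
Let $F:[0,U]^m\to\mathbb{R}^m$ be continuous, and suppose that $F_a(z)\ge0$ whenever $z_a=U$. Then there is a point $z$ with $F_a(z)\ge0$ and $z_aF_a(z)=0$ for all $a$.
\end{lemma}
\begin{proof}
Let $z$ be a fixed point of the continuous map that replaces each coordinate $z_a$ by the point of $[0,U]$ closest to $z_a-F_a(z)$. If $F_a(z)<0$, then $z_a<U$ and the map increases $z_a$. If $F_a(z)>0$ and $z_a>0$, the map decreases $z_a$. Neither is possible.\qed
\end{proof}

We also need that the natural relaxation of priority line cover has integrality gap at most~$2$.

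\begin{lemma}[{\cite[Theorem 3]{CGK}}]\label{lm:plc}
Let $G$ be a set of segments with weights $w_j\in\mathbb{N}$, and let $\chi\in[0,1]^G$. There is a set $E\subseteq G$ with $w(E)\le2\sum_{j\in G}w_j\chi_j$ and the following property. Whenever a point $t$ and a size $e$ satisfy $\sum_{j\in G:\,t\in I_j,\,p_j\ge e}\chi_j\ge1$, some $j\in E$ has $t\in I_j$ and $p_j\ge e$.
\end{lemma}

The goal of this section is the next lemma. The family in it does not depend on $O$.

\begin{lemma}\label{lm:large}
One can compute in polynomial time a family $\BB$ of subsets of $\Seg$ with the following property. For every $O\subseteq\Seg$ there is a set $E\subseteq\Seg\setminus O$ with $c(E)\le40\,c(O)/M$ such that, for all $t\in I$,
\[
Y_t:=\{j\in O: t\in I_j,\ p_j>s(t)\}\in\BB,\qquad\text{where } s(t):=\max\{p_j: j\in E,\ t\in I_j\}.
\]
\end{lemma}

\subsection{The Family of Descriptions}

Let $L\ge1$ be the least integer with $2^L\ge\max\{k,C\}$. The \emph{weight} $w_j$ of segment $j$ is the least power of two that is at least $c_j$. There are at most $L+1$ different weights, and $c_j\le w_j<2c_j$.

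A \emph{dyadic interval} has the form $[a2^h+1,(a+1)2^h]$ with integers $a\ge0$ and $0\le h\le L$. The maximal dyadic intervals contained in $I_j$ partition $I_j$ into at most $2L$ parts. For $t\in I_j$, let $Q_j(t)$ be the part that contains $t$, and let $2^{h_j(t)}$ be its length.

The family $\BB$ consists of all sets $A_0\cup A_1\cup A_2\cup A_3$ that can be obtained as follows.
\begin{enumerate}
\item Choose a point $t$ and a number $s$ that is $0$ or a segment size. Let $T=\{j: t\in I_j,\ p_j>s\}$.
\item Choose $\tau_0\le\dots\le\tau_L$ from $\{0,1,2,4,\ldots,2^L\}$. Let $A_0=\{j\in T: w_j\le\tau_{h_j(t)}\}$.
\item For each weight, list the segments of that weight in $T\setminus A_0$ by increasing $l_j$, breaking ties in a fixed way. Let $A_1$ consist of a prefix of each list, with $|A_1|\le2ML$. Choose $A_2$ in the same way, with the lists sorted by decreasing $r_j$.
\item Choose any set $A_3$ of at most $M$ segments.
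\end{enumerate}
The second step has $\binom{2L+2}{L+1}\le4^{L+1}$ options. Each of $A_1$ and $A_2$ is determined by $L+1$ non-negative integers with sum at most $2ML$, which gives at most $2^{2ML+L+1}$ options. Since $2^L\le2\max\{k,C\}$, the family can be listed in polynomial time. It contains the empty set.

\subsection{Balancing Supply and Need}

\begin{proof}[Lemma~\ref{lm:large}]
We introduce a price $z_{t,e}\in[0,5\cdot2^L]$ for every point $t$ and every segment size $e$. For an interval $Q$, let
\[
z(Q,e)=\sum_{t\in Q\cap I}\ \sum_{e'\le e}z_{t,e'}.
\]
A segment $j\notin O$ is supplied in the amount $\chi_j=\sigma\bigl(z(I_j,p_j)/w_j-1\bigr)$. A segment $j\in O$ creates need as long as the prices on its interval, or on the relevant dyadic part, are low. To express this, put $\nu_j(Q,e)=\sigma\bigl(5-z(Q,e)/w_j\bigr)$ and
\begin{align*}
\supply(t,e)&=\sum_{j\notin O:\ t\in I_j,\ p_j\ge e}\chi_j,\\
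\need(t,e)&=\frac1M\sum_{j\in O:\ t\in I_j,\ p_j\ge e}\Bigl(\nu_j(I_j,e)+\frac{\nu_j(Q_j(t),e)}{2L}\Bigr).
\end{align*}
Both are continuous in $z$, and $\need(t,e)=0$ when $z_{t,e}=5\cdot2^L$. By Lemma~\ref{lm:brouwer} we can fix prices such that $\supply(t,e)\ge\need(t,e)$ for all $(t,e)$, with equality whenever $z_{t,e}>0$.

\smallskip
\noindent\emph{The set $E$.}
For every segment $j$ and every interval $Q\subseteq I$ we have
\begin{equation}\label{eq:pay}
\sum_{t\in Q}\sum_e z_{t,e}\,\nu_j(Q,e)\le5w_j .
\end{equation}
Indeed, a non-zero term has $e\le e^*$, where $e^*$ is the largest size with $z(Q,e^*)<5w_j$, and these terms sum to at most $z(Q,e^*)$. We apply~\eqref{eq:pay} to $I_j$ and to each of its at most $2L$ dyadic parts. As $\chi_j>0$ implies $w_j<z(I_j,p_j)$, we obtain
\[
\sum_{j\notin O}w_j\chi_j\le\sum_{j\notin O}z(I_j,p_j)\chi_j=\sum_{t,e}z_{t,e}\,\supply(t,e)=\sum_{t,e}z_{t,e}\,\need(t,e)\le\frac{10\,w(O)}{M}.
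\]
Let $E$ be the set given by Lemma~\ref{lm:plc} for $G=\Seg\setminus O$. Then $c(E)\le20\,w(O)/M\le40\,c(O)/M$.

\smallskip
\noindent\emph{The description of $Y_t$.}
Fix $t$ and let $T=\{j: t\in I_j,\ p_j>s(t)\}$, so that $Y_t=T\cap O$. We may assume that $T\ne\emptyset$. Let $e$ be the least segment size larger than $s(t)$. No segment of $E$ that contains $t$ has size at least $e$, and hence $\need(t,e)\le\supply(t,e)<1$. This has three consequences.
\begin{enumerate}
\item[(a)] Every $j\in T$ with $z(I_j,e)\ge2w_j$ lies in $O$. Otherwise $z(I_j,p_j)\ge z(I_j,e)$ would give $\chi_j=1$, and so $\supply(t,e)\ge1$.
\item[(b)] Fewer than $M$ segments $j\in Y_t$ have $z(I_j,e)\le4w_j$, since each contributes at least $1/M$ to $\need(t,e)$.
\item[(c)] Fewer than $2ML$ segments $j\in Y_t$ have $z(Q_j(t),e)\le4w_j$, since each contributes at least $1/(2ML)$.
\end{enumerate}
Now define
\begin{align*}
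A_0&=\{j\in T: z(Q_j(t),e)\ge2w_j\},\\
A_1&=\{j\in T\setminus A_0: z([l_j,t],e)\ge2w_j\},\\
A_2&=\{j\in T\setminus A_0: z([t,r_j],e)\ge2w_j\},
\end{align*}
and $A_3=Y_t\setminus(A_0\cup A_1\cup A_2)$. By~(a) the first three sets lie in $Y_t$, so $Y_t=A_0\cup A_1\cup A_2\cup A_3$.

Let $Q^h$ be the dyadic interval of length $2^h$ that contains $t$, and let $\tau_h$ be the largest element of $\{0,1,2,4,\ldots,2^L\}$ with $2\tau_h\le z(Q^h,e)$. The intervals $Q^h$ are nested, so the $\tau_h$ are non-decreasing, and they produce $A_0$ in Step~2. Among the segments of one weight, the conditions that define $A_1$ and $A_2$ select prefixes of the lists in Step~3. Both sets are disjoint from $A_0$, so by~(c) each has fewer than $2ML$ elements. Finally, every $j\in A_3$ has $z(I_j,e)\le z([l_j,t],e)+z([t,r_j],e)<4w_j$, so $|A_3|<M$ by~(b). Therefore $Y_t\in\BB$.\qed
\end{proof}

\section{Prices for Small Segments}\label{sec:small}

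Fix a cover $O$, take $E$ and $s$ from Lemma~\ref{lm:large}, and let $S=O\cup E$. Since $E$ is disjoint from $O$,
\begin{equation}\label{eq:surplus}
\sum_{j\in S:\,t\in I_j}p_j\ge D_t+s(t)\qquad\text{for all }t\in I .
\end{equation}
Also $c(S)\le2c(O)$. We put $\Delta=48\,c(S)/M$.

The second system has one price $y_t\ge0$ per point, and we think of $y$ as a measure of length on the line. For $t\in I_j$, the distance from $t$ to the nearer end of $j$, in units of the density of $j$, is
\[
\rho_j(t)=\min\{y([l_j,t]),\,y([t,r_j])\}\,/\,d_j .
\]
The points with $y([l_j,t])<a\,d_j$ form a prefix of $I_j$, and the same holds on the right. Hence, for all $a>0$,
\begin{equation}\label{eq:ends}
y\bigl(\{t\in I_j:\rho_j(t)<a\}\bigr)\le2a\,d_j .
\end{equation}

Our plan will be allowed to ignore a segment $j\in S$ at the points with $\rho_j(t)\le1/M$. The next lemma compensates for this loss with short \emph{pieces} of unused segments. It also bounds the total value of the unused segments that are worth much more than their cost.

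\begin{lemma}\label{lm:small}
There are prices $y\in[0,2C]^I$, numbers $\Gamma_j\ge0$ for $j\notin S$, and a set $\ZZ$ of pairs $(j,Z)$, where $j\notin S$ and $Z\subseteq I_j$ is a non-empty interval, with the following properties.
\begin{enumerate}
\item[(i)] We have $\sum_{j\notin S}\Gamma_j\le\Delta$. If $j\notin S$ and $W\subseteq I_j$ is an interval such that $y(W)\ge32d_j$ and $p_j\le s(t)$ for all $t\in W$ with $y_t>0$, then $\Gamma_j\ge p_j\,y(W)/2$.
\item[(ii)] We have $\sum_{(j,Z)\in\ZZ}c_j\le8\Delta$. Every $(j,Z)\in\ZZ$ satisfies $y(Z\setminus\{\min Z\})<2d_j$, and $\rho_j(t)>2$ for all $t\in Z$.
\item[(iii)] For $t\in I$, let $G_t$ be the set of segments $j$ such that $t\in Z$ for some $(j,Z)\in\ZZ$. Then
\[
\sum_{j\in S:\ t\in I_j,\ \rho_j(t)\le1/M}p_j\ \le\ s(t)+p(G_t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\in I_j$ put $\alpha_j(t)=y([l_j,t])/d_j$. For $j\notin S$ and an integer $q\ge0$, the $q$-th piece of $j$ has the profile
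\[
\varphi_{jq}(t)=\begin{cases}\sigma(\rho_j(t)-2)\cdot\max\{0,\,1-|\alpha_j(t)-q|\}&\text{if }t\in I_j\text{ and }p_j\le s(t),\\ 0&\text{otherwise.}\end{cases}
\]
As $y$ ranges over a bounded set, only finitely many $q$ matter. The \emph{value} of this piece is $V_{jq}=p_j\sum_ty_t\varphi_{jq}(t)$, and it is supplied in the amount $\chi_{jq}=\sigma(8V_{jq}/c_j-1)$. Let
\[
\supply(t)=\sum_{j\notin S}\sum_q p_j\,\varphi_{jq}(t)\,\chi_{jq},\qquad
\loss(t)=\sum_{j\in S:\,t\in I_j}p_j\,\sigma\bigl(2-M\rho_j(t)\bigr).
\]
Both are continuous in $y$, because the condition $p_j\le s(t)$ does not involve $y$. If $y_t=2C$, then $\rho_j(t)\ge2$ for every $j$ with $t\in I_j$, and so $\loss(t)=0$. By Lemma~\ref{lm:brouwer} we can fix prices such that $\supply(t)\ge12\,\loss(t)$ for all $t$, with equality whenever $y_t>0$.

Define $\Gamma_j=\sum_qV_{jq}\chi_{jq}$. A segment $j$ contributes to $\loss(t)$ only if $\rho_j(t)<2/M$, so~\eqref{eq:ends} gives
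\[
\sum_{j\notin S}\Gamma_j=\sum_ty_t\,\supply(t)=12\sum_ty_t\,\loss(t)\le12\sum_{j\in S}p_j\frac{4d_j}{M}=\Delta .
\]
Since $\chi_{jq}>0$ implies $c_j<8V_{jq}$, it follows that
\begin{equation}\label{eq:fraccost}
\sum_{j,q}c_j\chi_{jq}\le8\Delta .
\end{equation}

\smallskip
\noindent\emph{Property (i).}
Let $j$ and $W$ be as in the statement, and put $V'_q=p_j\sum_{t\in W}y_t\varphi_{jq}(t)\le V_{jq}$. Every $t\in W$ with $y_t>0$ and $\rho_j(t)\ge3$ has $\sum_q\varphi_{jq}(t)=1$. By~\eqref{eq:ends} we get $\sum_qV'_q\ge p_jy(W)-6c_j$. On $W$ the function $\alpha_j$ varies by at most $y(W)/d_j$, so at most $y(W)/d_j+3$ indices $q$ have $V'_q>0$. Those with $\chi_{jq}<1$ satisfy $V'_q<c_j/4$. Keeping only the others, and using $p_jy(W)\ge32c_j$, we obtain
\[
\Gamma_j\ge p_jy(W)-6c_j-\frac{c_j}{4}\Bigl(\frac{y(W)}{d_j}+3\Bigr)\ge\frac34\,p_jy(W)-7c_j\ge\frac12\,p_jy(W).
\]

\smallskip
\noindent\emph{Property (ii).}
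Let $Z_{jq}=\{t\in I_j:\rho_j(t)>2,\ |\alpha_j(t)-q|<1\}$. This set is an interval, since $\alpha_j$ is monotone and $\rho_j$ is the minimum of a non-decreasing and a non-increasing function. It contains the support of $\varphi_{jq}$. If it is non-empty, then removing its first point leaves a set of total price less than $2d_j$. Moreover, $Z_{jq}$ and $Z_{jq'}$ are disjoint when $|q-q'|\ge2$.

For $\pi\in\{0,1\}$ and an integer $a\ge0$, let \emph{class} $(\pi,a)$ consist of the pieces $(j,q)$ with $Z_{jq}\ne\emptyset$, $q\equiv\pi\pmod2$ and $2^a\le p_j<2^{a+1}$. Let $m_{\pi a}(t)$ be the sum of $\chi_{jq}$ over the pieces of this class with $t\in Z_{jq}$. The incidence matrix of points and intervals is totally unimodular. Hence each class has a subset that contains every point $t$ at least $\lfloor m_{\pi a}(t)\rfloor$ times, and whose cost is at most the sum of $c_j\chi_{jq}$ over the class. Let $\ZZ$ consist of the pairs $(j,Z_{jq})$ for the pieces chosen in all classes. The cost bound in~(ii) follows from~\eqref{eq:fraccost}.

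\smallskip
\noindent\emph{Property (iii).}
The left-hand side is at most $\loss(t)$, so we may assume that $\loss(t)>s(t)$. Only segments of size at most $s(t)$ contribute to $\supply(t)$, and therefore
\[
12\,\loss(t)\le\supply(t)\le\sum_{\pi\in\{0,1\}}\ \sum_{a:\,2^a\le s(t)}2^{a+1}m_{\pi a}(t).
\]
For one of the two parities $\pi$ we thus have $\sum_{a:\,2^a\le s(t)}2^am_{\pi a}(t)\ge3\,\loss(t)$. The chosen pieces of that parity that contain $t$ belong to distinct segments. Consequently,
\[
p(G_t)\ge\sum_{a:\,2^a\le s(t)}2^a\bigl(m_{\pi a}(t)-1\bigr)\ge3\,\loss(t)-2s(t)\ge\loss(t),
\]
which proves~(iii).\qed
\end{proof}

\section{From Prices to a Plan}\label{sec:plan}

We now prove Lemma~\ref{lm:structure}. Its parameters are
\[
\beta=(100M)^M,\qquad b=2\beta+1,\qquad H=1+\bigl\lceil\log_2(3kCM\max_jp_j)\bigr\rceil .
\]
The family $\FF$ consists of all unions of at most two sets of the form
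\begin{equation}\label{eq:family}
\{j\in\Seg:\ j\text{ cuts }J,\ \ W\subseteq I_j,\ \ d_j\le d,\ \text{ and }\ (p_j\le p\ \text{ or }\ j\in Y)\},
\end{equation}
where $J$ and $W$ are intervals, $d$ and $p$ are real numbers, and $Y\in\BB$. The empty union is included. Each of $d$ and $p$ has at most $|\Seg|+1$ essentially different values, so $\FF$ can be listed in polynomial time.

We keep the cover $O$ and the objects $E$, $s$, $S$, $y$, $\Gamma$ and $\ZZ$ of the previous section. We construct a random plan that is always feasible, and then bound its expected cost.

\subsection{Cells and Carried Sets}

Choose $\theta$ uniformly in $[0,1)$ and put $\lambda_\ell=3kC\,\beta^{\theta-\ell}$ for $\ell\ge0$. Then
\begin{equation}\label{eq:range}
\lambda_0>y(I)\qquad\text{and}\qquad\lambda_H\le d_j/M\quad\text{for all }j .
\end{equation}
Next choose $\xi$ uniformly in $[0,\lambda_0)$. Associate with point $t$ the half-open real interval $\bigl(y([1,t-1]),\,y([1,t])\bigr]$, which has length $y_t$. For $\ell\ge1$, we say that $t$ is \emph{marked at level $\ell$} if this interval meets the grid $\xi+\lambda_\ell\mathbb{Z}$. No point is marked at level $0$.

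The \emph{cells} of level $\ell$ are the marked points, as singletons, and the maximal intervals of unmarked points, which we call \emph{runs}. The only cell of level $0$ is the run $I$. The following facts are immediate from the spacing of the grid.
\begin{itemize}
\item A run $J$ of level $\ell$ has $y(J)<\lambda_\ell$. Of two adjacent cells, at least one is a marked point.
\item An interval $W$ with $y(W)<\lambda_\ell$ contains at most one point marked at level $\ell$. If $\ell\ge1$ and $y(W)\ge\lambda_\ell$, it contains at least one.
\item The grids are nested, so level $\ell+1$ refines level $\ell$. A run of level $\ell$ contains at most $\beta$ points marked at level $\ell+1$, and so splits into at most $b$ cells.
\end{itemize}
The tree of our plan has one node at depth $\ell$ for every cell of level $\ell$, for $\ell=0,\ldots,H$.

Let $u$ be a node at depth $\ell$. Its \emph{left window} is the shortest interval $W$ that ends immediately before $J_u$ and has $y(W)\ge32M\lambda_\ell$, if there is one. The \emph{right window} is defined symmetrically. For a window $W$, let $t_W$ minimize $s(t)$ among the points $t\in W$ with $y_t>0$. The carried set $X_u$ is the union, over the windows $W$ of $u$, of
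\begin{equation}\label{eq:carried}
\{j\in\Seg:\ j\text{ cuts }J_u,\ \ W\subseteq I_j,\ \ d_j\le M\lambda_\ell,\ \text{ and }\ (p_j\le s(t_W)\ \text{ or }\ j\in S)\}.
\end{equation}
The root has no windows, so it carries the empty set.

A segment $j$ with $W\subseteq I_j$ and $p_j>s(t_W)$ contains $t_W$ and is not in $E$. It therefore lies in $S$ if and only if it lies in $Y_{t_W}$. By Lemma~\ref{lm:large}, the set~\eqref{eq:carried} has the form~\eqref{eq:family}, and thus $X_u\in\FF$. Note that we carry all small segments in~\eqref{eq:carried}, including those outside $S$. This keeps the description short, and Lemma~\ref{lm:small}(i) will pay for them.

\subsection{Purchases}

For a segment $j$ and a point $t\in I_j$, let $u(j,t)$ be the last node on the path of $t$ whose interval is not contained in $I_j$. It exists because $I_j\ne I$. Its interval contains $t$ and a point outside $I_j$, so it is a run that contains $[l_j,t]$ or $[t,r_j]$. Hence
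\begin{equation}\label{eq:depth}
\rho_j(t)\,d_j<\lambda_\ell,\qquad\text{where $\ell$ is the depth of }u(j,t).
\end{equation}
If $\rho_j(t)>1/M$, then $u=u(j,t)$ is an inner node by~\eqref{eq:range}. In that case $j$ is credited on the path of $t$ as soon as $j\in X_u\cup P_u$.

The purchased set $P_u$ of an inner node $u$ at depth $\ell$ consists of the following segments:
\begin{enumerate}
\item[(P1)] every $j\in S\setminus X_u$ such that $j$ cuts $J_u$, $d_j\le M\lambda_\ell$, and $I_j$ contains some cell of level $\ell+1$;
\item[(P2)] every $j\notin S$ that is carried by a child of $u$;
\item[(P3)] every $j$ such that $u=u(j,t)$ for some $(j,Z)\in\ZZ$ and some $t\in Z$.
\end{enumerate}

\begin{lemma}\label{lm:feasible}
For every $\theta$ and $\xi$, the construction is a feasible plan.
\end{lemma}
\begin{proof}
Let $v$ be a child of a node $u$ at depth $\ell$, and let $j\in X_v$. If $j\notin S$, then $j\in P_u$ by~(P2). Suppose that $j\in S$. Since $j$ cuts $J_v$, it cuts $J_u$, and $d_j\le M\lambda_{\ell+1}\le M\lambda_\ell$. Moreover, $I_j$ contains a window of $v$, and hence a point marked at level $\ell+1$. So $j\in X_u$, or else $j\in P_u$ by~(P1). The construction is therefore a plan.

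Fix a point $t$, and consider $j\in S$ with $t\in I_j$ and $\rho_j(t)>1/M$. Let $u=u(j,t)$ have depth $\ell$. Then $j$ cuts $J_u$, we have $d_j<M\lambda_\ell$ by~\eqref{eq:depth}, and $I_j$ contains the next cell on the path of $t$. By~(P1) we get $j\in X_u\cup P_u$, so $j$ is credited on this path. The segments of $G_t$ lie outside $S$, and they are credited on it by~(P3). By~\eqref{eq:surplus} and Lemma~\ref{lm:small}(iii), the credited size is at least
\[
D_t+s(t)-\sum_{j\in S:\ t\in I_j,\ \rho_j(t)\le1/M}p_j\ +\ p(G_t)\ \ge\ D_t ,
\]
as required.\qed
\end{proof}

\begin{lemma}\label{lm:cost}
The expected cost of the plan is at most $f(O)+\delta\,c(O)$.
\end{lemma}
\begin{proof}
We treat the three rules in turn. By subadditivity, we may charge $c_j$ for a purchase of $j$ whenever this is convenient.

\smallskip
\noindent\emph{Rule (P1).}
Consider a segment $j\in S$ to which the rule applies somewhere. Let $\ell_0$ be the least level such that $I_j$ contains a cell of level $\ell_0+1$. Then $I_j$ contains no cell of level $\ell_0$, so it lies inside a single run of that level. We call the corresponding node the \emph{home} of $j$. It depends only on $I_j$, and so all segments of one item have the same home. The purchases that~(P1) makes at homes therefore cost at most $f(S)\le f(O)+c(E)$ in total.

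Any other purchase of $j$ takes place at a node $u$ of depth $\ell>\ell_0$. Here $I_j$ contains a cell of level $\ell$ and also cuts $J_u$. Thus it meets two adjacent cells, and so contains a point marked at level $\ell$. Furthermore, $I_j$ extends beyond $J_u$ on exactly one side, and $J_u$ is a run. If we had $y(I_j)\ge33M\lambda_\ell$, the part of $I_j$ outside $J_u$ would contain a window of $u$. This would give $j\in X_u$, which~(P1) excludes.

Write $\Lambda=y(I_j)$, and let $\mu_j$ be the number of levels $\ell\ge1$ with $\lambda_\ell>\Lambda/(33M)$ at which $I_j$ contains a marked point. Since $j$ cuts at most two cells per level, it is purchased at most $2\mu_j$ times away from its home. If $\Lambda=0$, then $\mu_j=0$. Otherwise, given $\theta$, the probability that $I_j$ contains a point marked at level $\ell$ is at most $\min\{1,\Lambda/\lambda_\ell\}$. The numbers $\ln\lambda_\ell$ form a uniformly shifted progression with step $\ln\beta$. Hence
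\[
\mathbb{E}[\mu_j]\le\frac1{\ln\beta}\int_{\Lambda/(33M)}^\infty\min\Bigl\{1,\frac\Lambda x\Bigr\}\,\frac{dx}{x}=\frac{1+\ln(33M)}{M\ln(100M)}\le\frac1M .
\]
The purchases away from homes thus have expected cost at most $2c(S)/M$.

\smallskip
\noindent\emph{Rule (P2).}
Suppose that $j\notin S$ is carried by a node at depth $\ell$, through a window $W$. Then $y(W)\ge32M\lambda_\ell\ge32d_j$, and $p_j\le s(t_W)\le s(t)$ for all $t\in W$ with $y_t>0$. By Lemma~\ref{lm:small}(i),
\[
c_j=p_jd_j\le Mp_j\lambda_\ell\le\Gamma_j/16 .
\]
At most two nodes per level carry $j$, and the middle term $Mp_j\lambda_\ell$ decreases by a factor $\beta\ge2$ from one level to the next. Summing over the levels at which $j$ is carried, its purchases cost at most $2\cdot2\cdot\Gamma_j/16$. The total for this rule is at most $\Delta/4$.

\smallskip
\noindent\emph{Rule (P3).}
Fix $(j,Z)\in\ZZ$. All $t\in Z$ have $\rho_j(t)>2$, so $2d_j<\lambda_0$. Let $\ell<H$ be the last level with $\lambda_\ell>2d_j$. By~\eqref{eq:depth}, for $t\in Z$ the node $u(j,t)$ has depth at most $\ell$. It is therefore determined by the cell of level $\ell$ that contains $t$. By Lemma~\ref{lm:small}(ii), the interval $Z\setminus\{\min Z\}$ contains at most one point marked at level $\ell$, and so meets at most three cells of that level. The pair $(j,Z)$ thus causes at most four purchases. The total for this rule is at most $32\Delta$.

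\smallskip
Finally, recall that $c(E)\le40\,c(O)/M$, $c(S)\le2c(O)$ and $\Delta\le96\,c(O)/M$. The expected cost is at most
\[
f(O)+c(E)+\frac{2c(S)}{M}+33\Delta\le f(O)+\frac{3212}{M}\,c(O)\le f(O)+\delta\,c(O),
\]
by the choice of $M$.\qed
\end{proof}

Some choice of $\theta$ and $\xi$ gives a plan whose cost is at most the expectation. Together with Lemma~\ref{lm:feasible}, this proves Lemma~\ref{lm:structure}.

\section{Arbitrary Cost Functions}\label{sec:oracle}

It remains to turn an instance in the oracle model into a segmented one. We round the costs geometrically, as in~\cite{BP,FMV}. Theorem~\ref{thm:segmented} charges the sum $c(O)$ only in its error term, so we can afford a ratio close to~$1$ between consecutive costs.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$ there is a deterministic polynomial-time $(1+\varepsilon)$-approximation algorithm for \NLUFP{}, both in the list model and in the oracle model. In particular, UFP-cover admits a PTAS.
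\end{theorem}
\begin{proof}
Let $\varepsilon\in(0,1]$ be rational and let $D=\max_tD_t$. We may assume that $\OPT$ is finite and that all heights are at most $D$. Subtracting the unavoidable costs $f_i(0)$ only makes the approximation task harder, so we also assume that $f_i(0)=0$. Binary search finds the largest height of cost zero for each item, which settles the case $\OPT=0$.

Otherwise, we try polynomially many powers of two for a number $B$ with $\OPT\le B\le2\,\OPT$, and keep the best solution found. This is possible because the values of the $f_i$ have polynomially many bits. Consider the correct $B$, and put $\eta=\varepsilon B/n$.

Define $a_0=1$ and $a_{q+1}=\lceil(1+\varepsilon)a_q\rceil$, and stop at the first term $C\ge n/\varepsilon$. Then $C=O(n/\varepsilon)$. For an integer $1\le v\le C$, the first term $a_q\ge v$ satisfies $a_q\le(1+\varepsilon)v$. This is clear for $q=0$, and otherwise follows from $a_{q-1}\le v-1$.

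Let $h_{iq}$ be the largest $x\le D$ with $f_i(x)\le\eta a_q$, found by binary search, and let $h_{i,-1}=0$. Whenever $h_{iq}>h_{i,q-1}$, we give item $i$ a segment $(i,q)$ of size $h_{iq}-h_{i,q-1}$ and cost $a_q$.

A cover $X$ yields a solution of cost at most $\eta f(X)$. Indeed, set $x_i=h_{iq}$ for the largest $q$ with $(i,q)\in X$, and $x_i=0$ if there is none. Then $x_i$ is at least the total size of the segments of $i$ in $X$, and $f_i(x_i)\le\eta a_q$.

Conversely, let $x^*$ be an optimal solution. Let $q_i$ be the least index with $a_{q_i}\ge\max\{1,\lceil f_i(x_i^*)/\eta\rceil\}$, which exists since $f_i(x^*_i)/\eta\le n/\varepsilon$. Let $O$ consist of all segments $(i,q)$ with $q\le q_i$. Those of item $i$ have total size $h_{i,q_i}\ge x_i^*$, so $O$ is a cover. Moreover,
\[
\eta f(O)\le(1+\varepsilon)(\OPT+n\eta)\le(1+\varepsilon)(1+2\varepsilon)\,\OPT .
\]
The costs of the segments of one item grow by a factor of at least $1+\varepsilon$, and hence $c(O)\le(1+1/\varepsilon)f(O)\le2f(O)/\varepsilon$.

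Applying Theorem~\ref{thm:segmented} with $\delta=\varepsilon^2/2$, we find in polynomial time a cover $X$ with $f(X)\le(1+\varepsilon)f(O)$. The resulting solution costs at most $(1+\varepsilon)^2(1+2\varepsilon)\,\OPT\le(1+11\varepsilon)\,\OPT$. Rescaling $\varepsilon$ completes the proof.\qed
\end{proof}

\noindent\textbf{Remark}: The degree of the running time is $2^{O(\varepsilon^{-2}\log(2/\varepsilon))}$, and we have made no attempt to reduce it. The theorem settles which ratios are achievable in polynomial time, but it does not give a practical substitute for the primal-dual algorithm of~\cite{FMV}.

\end{document}
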